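# Bohr topologies are classified by lattice isogenies

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an abelian group $G$, let $G^\#$ be $G$ with its Bohr topology. We prove that every continuous map $G^\#\to H^\#$ is locally piecewise affine. We deduce a complete classification of the spaces $G^\#$: for infinite groups, $G^\#$ and $H^\#$ are homeomorphic exactly when they are isomorphic up to lattice isogenies in the sense of Braunling and Ren. This is an explicit algebraic condition on $G$ and $H$. In particular, $\mathbb Z^\#$, $(\mathbb Z^2)^\#$ and $\mathbb Q^\#$ are pairwise non-homeomorphic. We also determine when $G^\#$ embeds in $H^\#$ and which subgroups are retracts. The latter answers van Douwen's retract question of 1990 in the negative.

## 1. Introduction

All groups are abelian. The *Bohr topology* of $G$ is the coarsest topology making every homomorphism $G\to\mathbb T=\mathbb R/\mathbb Z$ continuous. The resulting topological group $G^\#$ is dense in the Bohr compactification $bG$. We write $\approx$ for homeomorphism, $\operatorname{rk}$ for torsion-free rank, and $G^{(\omega)}$ for the direct sum of countably many copies of $G$.

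### 1.1. The problems and the previous results

**The homeomorphism problem.** Van Douwen asked whether $|G|=|H|$ implies $G^\#\approx H^\#$; see [D1, Question 4.1]. Kunen [K] and, independently, Dikranjan and Watson [DW] found counterexamples among groups of prime exponent. This left the problem of deciding when $G^\#\approx H^\#$; see [D1, §4] and the problem list [DS]. The best results known to me are the following.

- Infinite groups with isomorphic subgroups of finite index have homeomorphic Bohr topologies (Hart and Kunen [HK]).
- If $A\le G$ is finitely generated, then $G^\#\approx A^\#\times(G/A)^\#$ (Comfort, Hernández and Trigos-Arrieta [CHT]).
- Having finite exponent is a topological invariant. If $K$ is infinite of prime exponent, then $G^\#\approx K^\#$ exactly when $G$ is the product of $K$ and a finite group (Givens and Kunen [GK]).
- "Straightening theorems" show that continuous maps are affine on certain thin infinite sets. They apply when both groups have finite exponent (de Leo and Dikranjan [LD]), or when the domain is a very large torsion group [D1, §4.2].

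These obstructions come from Ramsey theory and depend on torsion. To my knowledge, no two torsion-free groups of the same cardinality had been distinguished. The classification was also open for groups of exponent 4.

**The retract problem.** Van Douwen [vD, Question 4.12] asked whether every subgroup of $G^\#$ is a retract of $G^\#$. Gladdines found a closed *subset* that is not a retract; see [D1, §5]. Subgroups $H$ for which $G^\#\to(G/H)^\#$ has a continuous section are retracts. Such sections are studied in [CHT, D2] and recently in [FHH], and they need not exist [CHT]. This did not decide van Douwen's question; see [D1, §5.1].

### 1.2. New results

Let $S$ be a topological group and $T$ a group. A *local homomorphism* is a map $L\colon V\to T$, defined on an open neighbourhood $V$ of $0$ in $S$, such that $L(x+y)=L(x)+L(y)$ whenever $x,y,x+y\in V$. For example, fix $\theta\in\mathbb R$. On the set of $n\in\mathbb Z^\#$ for which $\theta n$ has distance less than $1/4$ from $\mathbb Z$, the integer nearest to $\theta n$ is a local homomorphism.

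There are no cardinality restrictions in the following theorems.

**Theorem A (continuous maps).** *Let $U\subseteq G^\#$ be open. A map $f\colon U\to H^\#$ is continuous if and only if, for each $a\in U$, there are an open neighbourhood $V\subseteq U-a$ of $0$ and finitely many local homomorphisms $L_1,\dots,L_r\colon V\to H$ such that*
$$f(a+x)-f(a)\in\{L_1(x),\dots,L_r(x)\}\qquad\text{for all }x\in V.$$

Following Braunling and Ren [BR], let $\mathsf{PGA}$ be the category of Hausdorff groups generated by a precompact neighbourhood of $0$. By a *lattice isogeny* we mean a continuous open homomorphism whose kernel and cokernel are discrete and finitely generated.

**Theorem B (homeomorphisms).** *For infinite groups $G$ and $H$, the following are equivalent.*

1. *$G^\#\approx H^\#$.*
2. *Some nonempty open subset of $G^\#$ is homeomorphic to an open subset of $H^\#$.*
3. *There are subgroups $G_0\le G$ and $H_0\le H$ of finite index, and finitely generated subgroups $A\le G_0$ and $B\le H_0$, such that*
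$$\operatorname{rk}A=\operatorname{rk}B\qquad\text{and}\qquad G_0/A\cong H_0/B.$$
4. *There are lattice isogenies $G^\#\leftarrow P\to H^\#$ with $P\in\mathsf{PGA}$.*
5. *The complexes $[G\to bG]$ and $[H\to bH]$, with $G$ and $H$ discrete, are isomorphic in the left heart of the category of locally compact abelian groups.*

**Theorem C (embeddings).** *For infinite groups $G$ and $H$, the following are equivalent.*

1. *There is a continuous injection $G^\#\to H^\#$.*
2. *$G^\#$ is homeomorphic to a closed subspace of $H^\#$.*
3. *There are a subgroup $G_0\le G$ of finite index and finitely generated subgroups $A\le G_0$ and $B\le H$ such that $\operatorname{rk}A\le\operatorname{rk}B$ and $G_0/A$ is isomorphic to a subgroup of $H/B$.*

**Theorem D (retracts).** *For a subgroup $H\le G$, the following are equivalent.*

1. *$H^\#$ is a retract of $G^\#$.*
2. *The map $G^\#\to(G/H)^\#$ has a continuous section.*
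3. *There are subgroups $B\le H\le G_0\le G$, with $B$ finitely generated and $G/G_0$ finite, such that $H/B$ is a direct summand of $G_0/B$.*

*In particular, for a prime $p$ and $G=(\mathbb Z/p^2)^{(\omega)}$, the subgroup $pG$ is not a retract of $G^\#$.*

Section 6 gives consequences, including Dikranjan's conjectured Strong Straightening Law.

### 1.3. Method

The key idea of [BR] is to treat a dense injection of a discrete group into a compact group as a single object. Morphisms between such objects are roofs, and roofs can be dualized. By passing to a compactly generated open subgroup, a roof can be rewritten so that its invertible leg is a lattice isogeny [BR, §8].

We apply this idea to $G\to bG$. The new difficulty is to produce a roof from a map with no algebraic properties. We find one between the compact dual groups (Lemma 3.2), dualize it (Lemma 3.1), and rewrite it as in [BR] (Proposition 2.3). The main theorem of [BR] is quoted only for condition (5) of Theorem B.

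Detecting additive quadruples by a fourth moment is an idea from Gowers [G]. Theorem A may be viewed as a topological analogue of Cohen's theorem [C] that homomorphisms of group algebras come from piecewise affine maps.

### 1.4. Standard facts

Write $\widehat G$ for the Pontryagin dual, $e(t)=e^{2\pi it}$, and $\|t\|$ for the distance from $t\in\mathbb T$ to $0$. We use the following facts freely; see [D1, §2], [HR] and [BR, §6].

- Homomorphisms are Bohr continuous. Subgroups of $G^\#$ are closed and carry their own Bohr topology. Subgroups of finite index are open. Also $(G\times H)^\#=G^\#\times H^\#$.
- $G^\#$ is Hausdorff and precompact. For each neighbourhood $V$ of $0$, every subset $S$ is covered by finitely many sets $x+V$ with $x\in S$.
- $bG$ is the dual of $\widehat G$ taken with the discrete topology.
- The completion of a locally precompact Hausdorff group is locally compact.
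- A compactly generated locally compact group is isomorphic to $\mathbb R^a\times\mathbb Z^b\times C$ with $C$ compact.
- Discrete subgroups of Hausdorff groups are closed. Continuous characters extend from closed subgroups of locally compact groups.

## 2. Local homomorphisms and roofs

**Lemma 2.1 (graph topology).** *Let $S$ be a Hausdorff group and $\lambda\colon W\to T$ a local homomorphism on $S$. For $W'\subseteq W$, put $\Gamma(W')=\{(x,\lambda(x)):x\in W'\}$.*

*The sets $\Gamma(W')$, for open neighbourhoods $W'\subseteq W$ of $0$, form a base of open neighbourhoods of $0$ for a Hausdorff group topology on $S\times T$. The projection to $S$ is continuous and open, has discrete kernel, and maps $\Gamma(W)$ homeomorphically onto $W$. If $T$ is a topological group and $\lambda$ is continuous, the projection to $T$ is also continuous.*

*Proof.* If $W''-W''\subseteq W'$, then $\Gamma(W'')-\Gamma(W'')\subseteq\Gamma(W')$. So these sets define a group topology. It is Hausdorff because their intersection is $\{0\}$.

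If $a+W''\subseteq W'$, then $(a,\lambda(a))+\Gamma(W'')\subseteq\Gamma(W')$. So $\Gamma(W')$ is open. The two projections send $\Gamma(W')$ onto $W'$ and $\lambda(W')$, and the first is injective on $\Gamma(W)$. This gives the remaining assertions. ∎

**Lemma 2.2.** *Let $L\colon V\to H$ be a local homomorphism on $G^\#$. Then $\Gamma(V)$ is precompact in the graph topology, and $L\colon V\to H^\#$ is continuous.*

*Proof.* Given an open neighbourhood $V'\subseteq V$ of $0$, cover $V$ by finitely many sets $x_i+V'$ with $x_i\in V$. The sets $(x_i,L(x_i))+\Gamma(V')$ cover $\Gamma(V)$. So $\Gamma(V)$ is precompact.

The completion of $G\times H$ in the graph topology is therefore locally compact, and it contains $0\times H$ as a discrete subgroup. Extend a given $\chi\in\widehat H$ to a continuous character $\theta$ of the completion. Then
$$\chi(L(x))=\theta(x,L(x))-\theta(x,0).$$
The first term is continuous on $V$ by Lemma 2.1. The second is a character of $G$, so it is Bohr continuous. Thus $\chi\circ L$ is continuous for every $\chi$. ∎

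The next proposition adapts the rewriting argument of [BR, Lemma 8.1 and Theorem 8.3], and also keeps track of ranks.

**Proposition 2.3.** *Let $L\colon V\to H$ be a local homomorphism on $G^\#$.*

*(a) There are a subgroup $G_0\supseteq V$ of finite index in $G$, a finitely generated $B\le H$, and a homomorphism $\ell\colon G_0\to H/B$ with $\ell(x)=L(x)+B$ for $x\in V$.*

*These can be chosen so that the following also hold.*

*(b) If $L$ is injective, then $A=\ker\ell$ is finitely generated and $\operatorname{rk}A\le\operatorname{rk}B$.*

*(c) If $L$ is injective and open, then $\ell(G_0)$ has finite index and $\operatorname{rk}A=\operatorname{rk}B$. Moreover, there are lattice isogenies $G^\#\leftarrow P\to H^\#$ with $P\in\mathsf{PGA}$.*

*Proof.* Let $P$ be the subgroup of $G\times H$ generated by $\Gamma=\Gamma(V)$, with the graph topology. By Lemmas 2.1 and 2.2, $P\in\mathsf{PGA}$, and the projections $\alpha\colon P\to G^\#$ and $\beta\colon P\to H^\#$ are continuous. The map $\alpha$ is open and has discrete kernel.

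The closure of $\Gamma$ in the completion $\overline P$ is a compact neighbourhood of $0$. It generates a subgroup that is open and dense, hence equal to $\overline P$. By the structure theorem, there is a proper continuous homomorphism $\tau\colon\overline P\to\mathbb R^n$ whose image spans $\mathbb R^n$. By density, $\tau(P)$ also spans $\mathbb R^n$.

*Claim. Every discrete subgroup $K\le P$ is finitely generated of rank at most $n$. If $P=K+\Gamma+F$ for a finite set $F$, then the rank is $n$.*

Indeed, $K$ is closed in $\overline P$, so it meets each compact set in a finite set. Hence $\tau|_K$ has finite kernel and discrete image. So $K$ is finitely generated, of rank $\dim\operatorname{span}\tau(K)$. If $P=K+\Gamma+F$, the image of $P$ in $\mathbb R^n/\operatorname{span}\tau(K)$ is a bounded subgroup, hence zero. This proves the claim.

The subgroup $G_0=\alpha(P)$ contains $V$, so it has finite index. It is covered by finitely many translates of $V=\alpha(\Gamma)$ by its own elements. Therefore $P=\ker\alpha+\Gamma+F$ with $F$ finite, and $\ker\alpha$ is finitely generated of rank $n$.

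Put $B=\beta(\ker\alpha)\cong\ker\alpha$, and define $\ell(\alpha(z))=\beta(z)+B$ for $z\in P$. This proves (a). Note that
$$\ker\ell=\alpha(\ker\alpha+\ker\beta)=\alpha(\ker\beta)\cong\ker\beta .$$

If $L$ is injective, then $\Gamma\cap\ker\beta=\{0\}$. So $\ker\beta$ is discrete, and the claim gives (b).

If $L$ is also open, then $\beta$ is open. The argument given for $\alpha$ shows that $\beta(P)$ has finite index and that $\operatorname{rk}\ker\beta=n$. This gives (c). ∎

## 3. Borel maps between compact duals

In this section $G$ and $H$ are countable. Put $X=\widehat G$ and $Y=\widehat H$. These are compact metrizable groups. Let $m$ be Haar probability measure on $Y$.

We first dualize a roof.

**Lemma 3.1.** *Let $\lambda\colon W\to X$ be a continuous local homomorphism on $Y$. There is a local homomorphism $L\colon V\to H$ on $G^\#$ with the following property. For every compact $D\subseteq W$ and every $\eta>0$, there is a finite $F\subseteq H$ such that, for $x\in V$ and $h\in H$,*
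$$\Big|\int_D e\big(\lambda(\chi)(x)+\chi(h)\big)\,dm(\chi)\Big|\ge\eta\quad\Longrightarrow\quad h\in L(x)+F.$$

*Proof.* Let $Z$ be $Y\times X$ with the graph topology of $\lambda$. By Lemma 2.1, $Z$ is locally compact, $0\times X$ is a discrete subgroup, and the quotient is $Y$.

Let $M=\widehat Z$. By Pontryagin duality, restriction to $0\times X$ is a continuous open surjection $\pi\colon M\to bG$. Its kernel is the discrete group $\widehat Y=H$. Both projections of $Z$ are continuous, so we can define a homomorphism
$$\iota\colon G\times H\to M,\qquad \iota(x,h)(\chi,\gamma)=\gamma(x)+\chi(h).$$
It satisfies $\pi\iota(x,h)=x$, and it maps $0\times H$ bijectively onto $\ker\pi$.

Choose a symmetric, relatively compact, open neighbourhood $O$ of $0$ in $M$ with $(O+O+O)\cap\ker\pi=\{0\}$. Put $V=G\cap\pi(O)$. For $x\in V$ there is a unique $L(x)\in H$ with $\iota(x,L(x))\in O$. If $x,y,x+y\in V$, then
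$$\iota\big(0,L(x)+L(y)-L(x+y)\big)\in(O+O+O)\cap\ker\pi=\{0\}.$$
So $L$ is a local homomorphism.

Normalize Haar measure on $Z$ so that $\Gamma(W)\to W$ preserves measure. The integral in the statement is then the Fourier transform of $1_{\Gamma(D)}\in L^1(Z)$ at $\iota(x,h)$. By the Riemann–Lebesgue lemma, this transform has modulus less than $\eta$ outside some compact set $C\subseteq M$. If $x\in V$ and $\iota(x,h)\in C$, then
$$\iota(0,h-L(x))\in(C-\overline O)\cap\ker\pi .$$
The right side is a finite set independent of $x$ and $h$. ∎

Now let $E\subseteq Y$ be a Borel set and $\psi\colon E\to X$ a Borel map. An *affine piece* of $\psi$ is a compact set $D\subseteq E$ of positive measure for which there is a continuous local homomorphism $\lambda\colon W\to X$ with
$$D-D\subseteq W,\qquad \psi(s)-\psi(s')=\lambda(s-s')\quad(s,s'\in D).$$
Let $Q(\psi)$ be the Borel set of all $(s,t,a)\in Y^3$ such that $s,t,s+a,t+a\in E$ and
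$$\psi(s+a)-\psi(s)=\psi(t+a)-\psi(t).$$

**Lemma 3.2.** *If $Q(\psi)$ has positive measure, then $\psi$ has an affine piece.*

*Proof.* By Fubini's theorem, fix $t\in E$ whose section of $Q(\psi)$ has positive measure. Put $g(a)=\psi(t+a)-\psi(t)$ for $a\in E-t$, and put $B_s=\{a:(s,t,a)\in Q(\psi)\}$. Then
$$\psi(s+a)=\psi(s)+g(a)\qquad(a\in B_s),\tag{3.1}$$
and $m(B_s)>0$ for a set of $s$ of positive measure.

For each such $s$, consider the open ball of radius $m(B_s)/9$ about $1_{B_s}$ in $L^1(Y)$. Since $L^1(Y)$ is separable, countably many of these balls cover their union. Hence there is a set $B=B_{s_1}$, of measure $b>0$, such that the Borel set
$$E'=\{s\in E: m(B_s\triangle B)<b/9\}$$
has positive measure.

By Lusin's theorem, choose a compact $D_0\subseteq E'$ of positive measure on which $\psi$ is continuous. Translation is continuous in $L^1(Y)$. So, taking $D_0$ of small diameter, we may assume that
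$$m\big((B-u)\triangle B\big)<b/9\qquad(u\in D_0-D_0).$$

For $z=(u,\gamma)\in Y\times X$, define
$$A(z)=\{a\in B: a+u\in B,\ g(a+u)=g(a)+\gamma\},\qquad \rho(z)=m(B\setminus A(z)).$$
If $a\in A(z)$ and $a+u\in A(z')$, then $a\in A(z+z')$. Therefore
$$\rho(z+z')\le\rho(z)+\rho(z').$$
Also $\rho(0,\gamma)=b$ for every $\gamma\ne0$.

Consider the compact symmetric set
$$\Delta=\{(s-s',\psi(s)-\psi(s')):s,s'\in D_0\}\subseteq Y\times X .$$
Let $z=(u,\gamma)\in\Delta$ come from $s,s'$. Suppose that $a\in B\cap B_s$ and $a+u\in B\cap B_{s'}$. Since $s+a=s'+(a+u)$, equation (3.1) gives
$$\psi(s)+g(a)=\psi(s')+g(a+u).$$
So $a\in A(z)$. It follows that
$$\rho(z)\le m(B\setminus B_s)+m(B\setminus(B-u))+m(B\setminus B_{s'})<b/3.$$

Thus $\rho<b$ on $\Delta+\Delta+\Delta$, so this set meets $0\times X$ only in $0$. Consequently $\Delta$ is the graph of a function $\lambda\colon D_0-D_0\to X$, and $\lambda(u+v)=\lambda(u)+\lambda(v)$ whenever all three terms are defined. The function $\lambda$ is continuous because its graph is compact.

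By Steinhaus's theorem, $D_0-D_0$ contains an open neighbourhood $W$ of $0$. Any compact $D\subseteq D_0$ of positive measure and sufficiently small diameter is an affine piece. ∎

Fix a Følner sequence $(\Sigma_n)$ in $G$. Write
$$\operatorname{Av}_x\varphi(x)=\lim_{n\to\infty}\frac1{|\Sigma_n|}\sum_{x\in\Sigma_n}\varphi(x)$$
when the limit exists. For $\gamma\in X$, the Følner property gives
$$\operatorname{Av}_x e(\gamma(x))=\begin{cases}1,&\gamma=0,\\0,&\gamma\neq0.\end{cases}\tag{3.2}$$

Call $N\subseteq G$ *null* if $\operatorname{Av}1_N=0$. Subsets, translates and finite unions of null sets are null. If $\varphi\ge0$ and $\operatorname{Av}\varphi=0$, then $\{\varphi\ge\eta\}$ is null for each $\eta>0$. No nonempty open subset of $G^\#$ is null, because finitely many of its translates cover $G$.

For a Borel set $D\subseteq E$, define
$$\Phi_{\psi,D}(x,h)=\int_D e\big(\psi(\chi)(x)+\chi(h)\big)\,dm(\chi)\qquad(x\in G,\ h\in H).$$

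**Proposition 3.3.** *Let $\psi\colon E\to X$ be Borel and $\eta>0$. There are an open neighbourhood $V$ of $0$ in $G^\#$, finitely many local homomorphisms $L_j\colon V\to H$, a finite set $F\subseteq H$, and a null set $N\subseteq G$ such that*
$$x\in V\setminus N,\quad |\Phi_{\psi,E}(x,h)|\ge\eta\quad\Longrightarrow\quad h\in L_j(x)+F\ \text{ for some }j.$$

*Proof.* Choose a maximal disjoint family of affine pieces. It is countable, say $D_1,D_2,\dots$, and may be finite or empty. Put $E_0=E\setminus\bigcup_jD_j$. By Lemma 3.2 and maximality, $Q(\psi|_{E_0})$ has measure zero.

Let $u_x(\chi)=e(\psi(\chi)(x))$ on $E_0$, and $u_x=0$ elsewhere. Parseval's identity for the autocorrelation of $u_x$ gives
$$\sum_{h\in H}|\Phi_{\psi,E_0}(x,h)|^4=\iiint u_x(s+a)\,\overline{u_x(s)}\,\overline{u_x(t+a)}\,u_x(t)\,dm(s)\,dm(t)\,dm(a).$$
By (3.2) and dominated convergence, the average of the right side over $x$ is the measure of $Q(\psi|_{E_0})$, which is zero. Hence there is a null set $N$ such that
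$$|\Phi_{\psi,E_0}(x,h)|<\eta/3\qquad(x\notin N,\ h\in H).$$

Choose $r\ge0$ with $\sum_{j>r}m(D_j)<\eta/3$. If $x\notin N$ and $|\Phi_{\psi,E}(x,h)|\ge\eta$, then
$$|\Phi_{\psi,D_j}(x,h)|\ge\frac{\eta}{3(r+1)}\quad\text{for some }1\le j\le r.$$
Let $\lambda_j$ be the local homomorphism belonging to $D_j$, and fix $s_j\in D_j$. Substituting $\chi+s_j$ for $\chi$ gives
$$|\Phi_{\psi,D_j}(x,h)|=\Big|\int_{D_j-s_j}e\big(\lambda_j(\chi)(x)+\chi(h)\big)\,dm(\chi)\Big|.$$
Apply Lemma 3.1 for $j=1,\dots,r$. Take the intersection of the resulting neighbourhoods and the union of the resulting finite sets. ∎

## 4. Proof of Theorem A

The stated condition implies continuity at $a$, by Lemma 2.2. For the converse, translate so that $a=0$ and $f(0)=0$.

### 4.1. Countable groups

Suppose that $G$ and $H$ are countable, and keep the notation of Section 3.

**Step 1: a Borel choice of witnesses for continuity.** For $k\ge2$, let $R_k$ be the set of $(\chi,\gamma_1,\dots,\gamma_k)\in Y\times X^k$ such that, for all $x\in U$,
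$$\max_i\|\gamma_i(x)\|<1/k\quad\Longrightarrow\quad\|\chi(f(x))\|\le1/6.\tag{4.1}$$
For each $x$ this is a closed condition, so $R_k$ is compact.

Since $f$ is continuous at $0$, the projections of the sets $R_k$ cover $Y$. Fix $k$ such that the projection $E$ of $R_k$ has positive measure. A continuous surjection between compact metrizable spaces has a Borel section. So there are Borel maps $\psi_1,\dots,\psi_k\colon E\to X$ with
$$(\chi,\psi_1(\chi),\dots,\psi_k(\chi))\in R_k\qquad(\chi\in E).$$

**Step 2: large Fourier coefficients along the graph of $f$.** On $\mathbb T^k$, let
$$w(t)=\prod_{i=1}^k\max(0,1-k\|t_i\|).$$
Each factor is $k$ times the autocorrelation of an arc of length $1/k$. Hence
$$w(t)=\sum_{\mathbf n\in\mathbb Z^k}c_{\mathbf n}e(\mathbf n\cdot t),\qquad c_{\mathbf n}\ge0,\quad\sum_{\mathbf n} c_{\mathbf n}=1,\quad c_{\mathbf 0}>0.$$
Put $\psi_{\mathbf n}=\sum_in_i\psi_i$ and
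$$I(x,h)=\int_Ew\big(\psi_1(\chi)(x),\dots,\psi_k(\chi)(x)\big)\,e(\chi(h))\,dm(\chi)=\sum_{\mathbf n}c_{\mathbf n}\Phi_{\psi_{\mathbf n},E}(x,h).$$
By (4.1), $\operatorname{Re}e(\chi(f(x)))\ge1/2$ wherever the weight is nonzero. Thus
$$\operatorname{Re}I(x,f(x))\ge\tfrac12I(x,0)\qquad(x\in U).\tag{4.2}$$

Next, $I(x,0)=\hat\nu(x):=\int_Xe(\gamma(x))\,d\nu(\gamma)$, where $\nu$ is the finite positive measure
$$\nu=\sum_{\mathbf n}c_{\mathbf n}(\psi_{\mathbf n})_*(m|_E).$$
Put $\eta=c_{\mathbf 0}m(E)/8$, so that $\nu(\{0\})\ge8\eta$. Write $\nu=\nu_d+\nu_c$ for the decomposition into atomic and atomless parts.

The function $\hat\nu_d$ is an absolutely convergent sum of characters, so it is continuous on $G^\#$. Since $\hat\nu_d(0)\ge8\eta$, we have $\operatorname{Re}\hat\nu_d>6\eta$ on an open neighbourhood $V_0\subseteq U$ of $0$.

As in Wiener's lemma, (3.2) gives
$$\operatorname{Av}_x|\hat\nu_c(x)|^2=(\nu_c\times\nu_c)\{(\gamma,\gamma):\gamma\in X\}=0.$$
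So $|\hat\nu_c|<2\eta$ outside a null set $N_0$. Together with (4.2), this gives
$$|I(x,f(x))|>2\eta\qquad(x\in V_0\setminus N_0).$$

Choose a finite $S\subseteq\mathbb Z^k$ with $\sum_{\mathbf n\notin S}c_{\mathbf n}<\eta$. All the functions $\Phi_{\psi_{\mathbf n},E}$ have modulus at most $1$. So for each $x\in V_0\setminus N_0$ there is $\mathbf n\in S$ with
$$|\Phi_{\psi_{\mathbf n},E}(x,f(x))|\ge\eta .$$

**Step 3: removing the exceptional set.** Apply Proposition 3.3 to each $\psi_{\mathbf n}$ with $\mathbf n\in S$. We obtain an open neighbourhood $V\subseteq V_0$ of $0$, finitely many local homomorphisms $L_j\colon V\to H$, and a finite $F\subseteq H$ such that the sets
$$C_{j,h}=\{x\in V:f(x)=L_j(x)+h\}\qquad(h\in F)$$
cover $V$ up to a null set.

Both $f$ and $L_j$ are continuous on all of $V$, so each $C_{j,h}$ is closed in $V$. The uncovered part of $V$ is therefore open and null, hence empty. The sets $C_{j,h}$ with $h\ne0$ do not contain $0$. Removing them from $V$ proves the theorem for countable groups.

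### 4.2. Arbitrary groups

Call a countable subgroup $C\le G$ *$n$-good* if there are characters $\gamma_{1,C},\dots,\gamma_{n,C}\in\widehat G$ such that

- the set $V_C=\{x\in C:\max_i\|\gamma_{i,C}(x)\|<1/n\}$ is contained in $U$, and
- there are local homomorphisms $L_{1,C},\dots,L_{n,C}\colon V_C\to H$ on $C^\#$ with $f(x)\in\{L_{1,C}(x),\dots,L_{n,C}(x)\}$ for all $x\in V_C$.

Every countable $C$ is $n$-good for some $n$. To see this, apply §4.1 to $C$ and the subgroup generated by $f(U\cap C)$, and extend characters from $C$ to $G$.

Subgroups of $n$-good groups are $n$-good. Hence one $n$ works for all $C$. Otherwise, choose for each $n$ a subgroup $C_n$ that is not $n$-good; then the countable group $\sum_nC_n$ is not $n$-good for any $n$.

Fix such an $n$ and the data above for every $C$. Choose an ultrafilter $\mathcal U$ on the set of countable subgroups that contains $\{C:x\in C\}$ for every $x\in G$. Put
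$$\gamma_i=\lim_{\mathcal U}\gamma_{i,C}\in\widehat G,\qquad V=\{x\in G:\max_i\|\gamma_i(x)\|<1/n\}.$$
Each $x\in V$ lies in $V_C$ for $\mathcal U$-almost all $C$. In particular, $V\subseteq U$.

Let $H^*\supseteq H$ be the ultrapower of $H$ by $\mathcal U$. The formula $L_j(x)=[(L_{j,C}(x))_C]$ defines local homomorphisms $V\to H^*$. The sets
$$A_j=\{x\in V:f(x)=L_j(x)\}\qquad(1\le j\le n)$$
cover $V$. They are closed in $V$, by Lemma 2.2 applied to $H^*$.

Discard those $A_j$ with empty interior. Their union is nowhere dense, so the union of the remaining ones is dense and closed in $V$. Thus the remaining sets still cover $V$.

For each remaining $j$, take an interior point $a_j$ of $A_j$. For all $x$ near $0$,
$$L_j(x)=f(a_j+x)-f(a_j)\in H.$$
After shrinking $V$, these $L_j$ take values in $H$. This proves Theorem A. ∎

**Corollary 4.1.** *Let $U\subseteq G^\#$ be nonempty and open, and let $f\colon U\to H^\#$ be continuous. There are $a\in U$ and a local homomorphism $L\colon V\to H$ with $a+V\subseteq U$ and $f(a+x)=f(a)+L(x)$ for all $x\in V$.*

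*Proof.* Apply Theorem A at any $a_0\in U$. One of the finitely many relatively closed sets $\{x:f(a_0+x)=f(a_0)+L_j(x)\}$ has an interior point $x_0$. Take $a=a_0+x_0$, and restrict $L_j$ to a small neighbourhood of $0$. ∎

## 5. Proofs of Theorems B, C and D

Part (a) of the next lemma is from [CHT], and part (b) is from [HK]. We include short proofs.

**Lemma 5.1.**

*(a) If $A\le G$ is finitely generated, then $G^\#\to(G/A)^\#$ has a continuous section. Hence $G^\#\approx A^\#\times(G/A)^\#$.*

*(b) If $G$ is infinite and $F$ is a nonempty finite discrete space, then $G^\#\times F\approx G^\#$.*

*(c) If $G$ is infinite, $G_0\le G$ has finite index, and $A\le G_0$ is finitely generated of rank $n$, then $G^\#\approx(\mathbb Z^n\times G_0/A)^\#$.*

*Proof.* (a) Let $\sigma\colon\mathbb Q/\mathbb Z\to\mathbb Q$ choose the representative in $(\sqrt2-1,\sqrt2)$. For fixed $t$ and all $x$ near $0$, the difference $\sigma(t+x)-\sigma(t)$ is the representative of $x$ in $(-1/4,1/4)$. This is a local homomorphism of $x$, so $\sigma$ is Bohr continuous by Lemma 2.2.

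Thus $\mathbb Q\to\mathbb Q/\mathbb Z$ has a continuous section. Multiplication by $d\ge1$ on $\mathbb Q/\mathbb Z$ also has one, namely $t\mapsto\sigma(t)/d+\mathbb Z$.

Sections compose, so by induction we may assume that $A$ is cyclic. Identify $A$ with the kernel of one of these surjections $\pi\colon D\to\mathbb Q/\mathbb Z$, with continuous section $\sigma_D$. As $D$ is divisible, the inclusion $A\to D$ extends to a homomorphism $\varphi\colon G\to D$. Let $\bar\varphi\colon G/A\to\mathbb Q/\mathbb Z$ be induced by $\pi\varphi$.

The map $x\mapsto(x+A,\varphi(x))$ identifies $G$ with the subgroup $\{(y,z):\bar\varphi(y)=\pi(z)\}$ of $G/A\times D$. Then $s(y)=(y,\sigma_D\bar\varphi(y))$ is a continuous section. The map $(a,y)\mapsto a+s(y)$ is the required homeomorphism.

(b) Embed a countably infinite subgroup of $G$ in a countable divisible group, and extend the embedding to $G$. This gives a surjection $\varphi\colon G\to C$ with $C$ countably infinite. The space $C^\#$ is countable and regular, so it has a base of clopen sets. It has no isolated points.

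Enumerate $C$ and $C\times F$. We construct partitions of these spaces into clopen sets $U_i$ and $(U_i+c_i)\times\{k_i\}$, respectively. At step $i$, take the first uncovered points $c$ and $(c',k_i)$, and put $c_i=c'-c$. Choose a clopen $U_i\ni c$ so small that both new pieces are proper subsets of the uncovered parts.

Choose $g_i\in\varphi^{-1}(c_i)$. The map equal to $x\mapsto(x+g_i,k_i)$ on $\varphi^{-1}(U_i)$ is a homeomorphism $G^\#\to G^\#\times F$.

(c) Decompose $G$ into cosets of $G_0$, and apply (a) to $A\le G_0$. This gives $G^\#\approx(\mathbb Z^n\times G_0/A)^\#\times F$ with $F$ finite. Now apply (b). ∎

**Proof of Theorem B.** The implication (1)⇒(2) is trivial, and (3)⇒(1) follows from Lemma 5.1(c).

Assume (2), and apply Corollary 4.1 to the given homeomorphism. The resulting local homomorphism is injective and open. Proposition 2.3(c) gives (4). It also gives (3), with $H_0/B=\ell(G_0)$. A lattice isogeny is a local isomorphism, so (4)⇒(2). Thus (1)–(4) are equivalent.

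For (5), we use [BR, Theorem 10.1]. Let $P_d$ be $P$ with the discrete topology, and let $\overline P$ be its completion. That theorem says that $P\mapsto[P_d\to\overline P]$ induces a fully faithful functor into the left heart from the localization of $\mathsf{PGA}$ at the lattice isogenies. So (5) holds exactly when $G^\#$ and $H^\#$ are isomorphic in this localization. In particular, (4)⇒(5).

Conversely, consider the category of topological groups with germs at $0$ of continuous local homomorphisms as morphisms. The natural functor from $\mathsf{PGA}$ to this category inverts lattice isogenies, so it factors through the localization. Hence (5) implies that $G^\#$ and $H^\#$ are locally isomorphic, which gives (2). ∎

**Proof of Theorem C.** The implication (2)⇒(1) is trivial. Corollary 4.1 and Proposition 2.3(b) give (1)⇒(3).

Under (3), the group $\mathbb Z^{\operatorname{rk}A}\times G_0/A$ is isomorphic to a subgroup of $\mathbb Z^{\operatorname{rk}B}\times H/B$. Subgroups are closed in the Bohr topology, so Lemma 5.1(c) gives (2). ∎

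**Proof of Theorem D.** (3)⇒(2). The splitting gives a homomorphic section $G_0/H\to G_0/B$. Compose it with a continuous section $G_0/B\to G_0$ from Lemma 5.1(a). Extend the result by translation to the finitely many cosets of the open subgroup $G_0/H$ of $G/H$.

(2)⇒(1). If $s$ is a continuous section, then $x\mapsto x-s(x+H)+s(0)$ is a retraction onto $H$.

(1)⇒(3). Apply Theorem A at $0$ to a retraction. The finitely many relatively closed sets $\{x\in V\cap H:L_j(x)=x\}$ cover $V\cap H$. One of them has an interior point $a$ in $H^\#$. The corresponding $L=L_j$ satisfies
$$L(x)=L(a+x)-L(a)=x\qquad\text{for all }x\in H\text{ near }0.$$

Proposition 2.3(a) gives a subgroup $G_1\le G$ of finite index, a finitely generated $B_1\le H$, and a homomorphism $\ell\colon G_1\to H/B_1$ extending $L$ modulo $B_1$. The homomorphism
$$G_1\cap H\to H/B_1,\qquad x\mapsto\ell(x)-(x+B_1),$$
vanishes near $0$, so its image is finite. Write this image as $B/B_1$. Then $B$ is finitely generated.

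Modulo $B$, the map $\ell$ agrees with the quotient map $H\to H/B$ on $G_1\cap H$. The two maps therefore combine to a homomorphism from $G_0=G_1+H$ to $H/B$. It induces a projection of $G_0/B$ onto $H/B$, proving (3).

Finally, let $G=(\mathbb Z/p^2)^{(\omega)}$ and $H=pG$, and suppose that (3) holds. Then some homomorphism $G_0\to H/B$ restricts to the quotient map on $H$. It kills $pG_0\subseteq H$, because $pH=0$. So $pG_0\subseteq B$. But $B$ is finite, while $pG_0$ has finite index in the infinite group $H$. This is a contradiction. ∎

## 6. Consequences

**Corollary 6.1.** *Suppose that there is a continuous injection $G^\#\to H^\#$.*

*(a) $\operatorname{rk}G\le\operatorname{rk}H$.*

*(b) If $H$ is finitely generated, so is $G$.*

*(c) If $H$ is torsion-free, then $G$ has no infinite subgroup of prime exponent.*

*Proof.* We may assume that $G$ is infinite and use Theorem C(3). For (a),
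$$\operatorname{rk}G=\operatorname{rk}A+\operatorname{rk}(G_0/A)\le\operatorname{rk}B+\operatorname{rk}(H/B)=\operatorname{rk}H.$$
For (b), the groups $A$, $G_0/A$ and $G/G_0$ are all finitely generated.

For (c), by restricting the injection we may suppose that $G$ is infinite of exponent $p$. Then $G_0/A$ is infinite and embeds in $\{h\in H:ph\in B\}/B$. Multiplication by $p$ embeds this group in the finite group $B/pB$, a contradiction. ∎

So torsion-free rank is a topological invariant. For $n\ge1$, we have $G^\#\approx(\mathbb Z^n)^\#$ exactly when $G$ is the product of $\mathbb Z^n$ and a finite group. In particular, **$\mathbb Z^\#$, $(\mathbb Z^2)^\#$, $\mathbb Q^\#$ and $(\mathbb Q/\mathbb Z)^\#$ are pairwise non-homeomorphic.**

Part (a) shows that $\mathbb Z^\#$ has no continuous injection into a torsion group, answering [D1, Question 4.20]. Part (c) answers [D1, Question 4.11].

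**Corollary 6.2.** *Two subgroups of $\mathbb Q$ have homeomorphic Bohr topologies if and only if they are isomorphic.*

*Proof.* Let $G,H\le\mathbb Q$ be nonzero and satisfy Theorem B(3). If $A=B=0$, then $G_0\cong H_0$. Otherwise rescale so that $A=B=\mathbb Z$. Isomorphic subgroups of $\mathbb Q/\mathbb Z$ are equal, so again $G_0\cong H_0$. A subgroup of finite index in $G\le\mathbb Q$ has the form $dG$ with $d\ge1$. Hence $G\cong G_0\cong H_0\cong H$. ∎

**Corollary 6.3.** *Let $G$ be infinite of finite exponent. Then $G^\#\approx H^\#$ if and only if $G$ and $H$ have isomorphic subgroups of finite index.*

*Proof.* Sufficiency is Theorem B(3) with $A=B=0$. Conversely, in Theorem B(3) the group $A$ is finite. So $B$ is finite and $H$ has finite exponent.

Groups of finite exponent are direct sums of finite cyclic groups. Hence there are subgroups $G_1\le G_0$ and $H_1\le H_0$ of finite index with $G_1\cap A=0$ and $H_1\cap B=0$. Both embed with finite index in $G_0/A\cong H_0/B$. Intersect their images. ∎

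For example, $(\mathbb Z/4)^{(\omega)}$ and $(\mathbb Z/2)^{(\omega)}\oplus(\mathbb Z/4)^{(\omega)}$ embed in each other but have non-homeomorphic Bohr topologies. Indeed, for groups of exponent 4, finiteness of $\{x:2x=0\}/2G$ is unchanged on passing to a subgroup of finite index.

**Corollary 6.4.** *$H^\#$ is a retract of $G^\#$ for every group $G\supseteq H$ if and only if $H/B$ is divisible for some finitely generated $B\le H$.*

*Proof.* Divisible subgroups are direct summands, so Theorem D gives sufficiency. For necessity, take $G$ divisible. Then $G_0=G$ in Theorem D(3), and $H/B$ is a summand of a divisible group. ∎

By Theorem D, the same condition describes the class $\mathbf{ACCS}(\#)$ of [CHT, D2], consisting of the groups $H$ for which a continuous section always exists.

Likewise, the subgroup $H\le\mathbb Q$ generated by all $1/p$, with $p$ prime, is not a retract of $\mathbb Q^\#$. Indeed, for finitely generated $B\le H$, the group $H/B$ maps onto $\mathbb Z/p$ for all large $p$, so it is not divisible. Together with the example in Theorem D, this answers both parts of [D1, Question 5.6].

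Finally, we prove the Strong Straightening Law conjectured in [D1, §4.2.3].

**Corollary 6.5.** *Let $p$ be prime, let $G=(\mathbb Z/p)^{(\omega)}$ have basis $(e_i)_{i<\omega}$, and let $f\colon G^\#\to H^\#$ be continuous. There is an infinite $Z\subseteq\omega$ such that, on the set of sums of $p$ distinct vectors $e_i$ with $i\in Z$, the map $f-f(0)$ agrees with a homomorphism defined on their span.*

*Proof.* The subgroups of finite index form a base at $0$ in $G^\#$. So in Theorem A at $a=0$ we may take $V$ to be such a subgroup, and then the $L_j$ are homomorphisms.

Infinitely many $e_i$ lie in one coset of $V$, and any sum $x$ of $p$ of these lies in $V$. Colour each $p$-element set of such indices by the least $j$ for which $f(x)-f(0)=L_j(x)$. Ramsey's theorem gives $Z$. ∎

## References

[BR] O. Braunling and F. Ren, *Structure theorems for the heart of LCA*, arXiv:2512.03338.

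[C] P. J. Cohen, *On homomorphisms of group algebras*, Amer. J. Math. 82 (1960).

[CHT] W. W. Comfort, S. Hernández and F. J. Trigos-Arrieta, *Cross sections and homeomorphism classes in Abelian groups equipped with the Bohr topology*, Topology Appl. 115 (2001).

[D1] D. Dikranjan, *van Douwen's problems related to the Bohr topology*, Proceedings of the Ninth Prague Topological Symposium, Topology Atlas, 2002, 37–50; arXiv:math/0204120.

[D2] D. Dikranjan, *A class of abelian groups defined by continuous cross sections in the Bohr topology*, Rocky Mountain J. Math. 32 (2002).

[DS] D. Dikranjan and D. Shakhmatov, *Selected topics from the structure theory of topological groups*, in Open Problems in Topology II, Elsevier, 2007.

[DW] D. Dikranjan and S. Watson, *A solution to van Douwen's problem on Bohr topologies*, J. Pure Appl. Algebra 163 (2001).

[vD] E. K. van Douwen, *The maximal totally bounded group topology on G and the biggest minimal G-space, for Abelian groups G*, Topology Appl. 34 (1990).

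[FHH] M. V. Ferrer, S. Hernández-Muñoz and L. J. Hernández-Paricio, *Weak-split extensions of topological Abelian groups*, Electron. Res. Arch. 34 (2026), 1720–1741; arXiv:2606.08069.

[GK] B. N. Givens and K. Kunen, *Chromatic numbers and Bohr topologies*, Topology Appl. 131 (2003).

[G] W. T. Gowers, *A new proof of Szemerédi's theorem for arithmetic progressions of length four*, Geom. Funct. Anal. 8 (1998).

[HK] J. E. Hart and K. Kunen, *Bohr compactifications of discrete structures*, Fund. Math. 160 (1999).

[HR] E. Hewitt and K. A. Ross, *Abstract Harmonic Analysis I, II*, Springer, 1963 and 1970.

[K] K. Kunen, *Bohr topologies and partition theorems for vector spaces*, Topology Appl. 90 (1998).

[LD] L. de Leo and D. Dikranjan, *Straightening theorem for bounded Abelian groups*, Topology Appl. 155 (2008).
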